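# The maximal volume of hyperbolic links and polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use the concavity of hyperbolic volume as a function of dihedral angles to find the second term in two extremal problems. The largest volume of a hyperbolic link with at most $n$ crossings is $v_8n-\frac{7\pi}{3}\log n+O(\log\log n)$. The largest volume of a convex hyperbolic polyhedron with at most $n$ vertices is $2v_3n-\frac{11\pi}{10}\log n+O(1)$. Here $v_3$ and $v_8$ are the volumes of the regular ideal tetrahedron and octahedron. The upper bounds come from Lagrange multipliers for the linear equations satisfied by the angles.

## 1. Introduction

### 1.1. Overview

In the variational method of Rivin [Ri94] and Springborn [Sp], the angles of a triangulation are variables subject to linear equations. The volume is a concave function of these variables, and its maximum is the geometric solution. There the combinatorial type is given. We let it vary and ask: how large can the volume of a link with $n$ crossings, or of a polyhedron with $n$ vertices, be?

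The leading terms are known to be $v_8n$ and $2v_3n$. We determine the next term in both cases.

**Theorem 1.** *Let $V_{\rm link}(n)$ be the largest volume of a hyperbolic link that has a diagram with at most $n$ crossings. There is a constant $C$ such that, for all large $n$,*
$$v_8n-\tfrac{7\pi}{3}\log n-C\;\le\;V_{\rm link}(n)\;\le\;v_8n-\tfrac{7\pi}{3}\log n+10\pi\log\log n+C .$$
*The lower bound is achieved by alternating links.*

**Theorem 2.** *The supremum of the volumes of convex polyhedra in $\mathbb H^3$ with at most $n$ finite or ideal vertices is*
$$2v_3n-\tfrac{11\pi}{10}\log n+O(1).$$
*A simplicial ideal polyhedron with $n$ vertices whose volume is within $A$ of this supremum has $O(A+1)$ vertices of degree different from six.*

**Corollary.** *The largest volume of a right-angled ideal polyhedron with at most $n$ vertices is $\frac{v_8}{2}n-\frac{7\pi}{6}\log n+O(\log\log n)$.*

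These results do not give exact maxima for individual $n$. A gap of order $\log\log n$ remains in Theorem 1, and the links we construct need not be knots.

Section 2 contains the definitions and the concavity inequality. Section 3 reduces the theorems to four lemmas, which are proved in Sections 4–7.

### 1.2. Curvature and the volume deficit

This subsection is motivation only. Replace each triangle of a polyhedron by an equilateral one, or each crossing of a diagram by a square. The result is a sphere with cone points. The differences between the true angles and the regular ones form a flow whose sources are the cone points. It has a sink at the point from which the picture is projected. By concavity, the loss of volume is about one quarter of the energy of this flow.

With $k=6$ for triangles and $k=4$ for squares, the cheapest arrangement has $2k$ well separated cone points. Together they cost $\frac{\pi}{2(k-1)}\log n$, and the sink costs $\pi\log n$. This gives $\frac{11\pi}{10}$ and $\frac{7\pi}{6}$. A link pays twice, once on each side of the projection sphere.

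### 1.3. Related work

The bound $V_{\rm link}(n)\le v_8n$ comes from D. Thurston's decomposition into octahedra. Adams improved it to $v_8(n-5)+4v_3$ for $n\ge5$ [A13], and obtained bounds for individual diagrams from bipyramids [A17]. Champanerkar, Kofman and Purcell showed that the coefficient $v_8$ is optimal [CKP1]. Their estimate for weaving knots [CKP2] gives, with the best choice of parameters, volume $v_8n-O(n^{1/3})$.

Sleator, Tarjan and Thurston [STT] used subdivided icosahedra to construct ideal polyhedra of volume $2v_3n-O(\log n)$. Our constructions follow that idea. Abrosimov and Ogarko [AO] recently found the exact maxima for $8\le n\le12$. For right-angled ideal polyhedra, Atkinson [At] proved the upper bound $\frac{v_8}{2}(n-4)$, and the additive constant was improved in [ABEV]. In all three problems, the general upper bounds known to us improve the leading term only by a constant.

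The passage from angles to multipliers is the Legendre duality of [BS] and [BPS]. The relation between volume and the Dirichlet energy of a conformal factor is familiar from renormalized volume [KS]. The growth process in Section 4 adapts the ball construction of Jerrard [J] and Sandier [Sa] for Ginzburg–Landau vortices.

## 2. Angle systems and tiled spheres

The letters $c$ and $C$ denote positive absolute constants that may change from line to line.

### 2.1. The volume function

Let $Л(x)=-\int_0^x\log|2\sin\xi|\,d\xi$. An ideal tetrahedron with dihedral angles $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ has volume $V_0(\alpha)=\sum Л(\alpha_i)$ [Mi]. The function $V_0$ is concave on the triangle $\{\alpha_i\ge0,\ \sum\alpha_i=\pi\}$, with negative definite Hessian in the interior [Ri94, Sp].

We use two reference triples: $a=(\frac\pi3,\frac\pi3,\frac\pi3)$ for polyhedra and $a=(\frac\pi2,\frac\pi4,\frac\pi4)$ for links. For $x=\alpha-a$ put
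$$\psi(x)=V_0(a)+dV_0(a)\,x-V_0(a+x).$$
This function is convex, and
$$\psi(x)=\tfrac12\sum x_i^2\cot a_i+O(|x|^3),\qquad \psi(x)\ge c|x|^2. \tag{1}$$
For every triple of weights $w\in\mathbb R^3$,
$$\psi(x)\ \ge\ \langle x,w\rangle-q(w)-C\sum_{i<j}|w_i-w_j|^3, \tag{2}$$
where, for the two reference triples respectively,
$$q(w)=\frac1{2\sqrt3}\sum_{i<j}(w_i-w_j)^2,\qquad q(w)=\tfrac12\big((w_2-w_1)^2+(w_3-w_1)^2\big).$$
Indeed, the Legendre transform of $\psi$ depends only on the differences $w_i-w_j$. It is smooth where they are small, with quadratic Taylor polynomial $q$ by (1), and it grows at most linearly.

### 2.2. Tiled spheres

A *tiled sphere* $T$ is a sphere glued from unit equilateral triangles ($k=6$) or from unit squares ($k=4$). A vertex $v$ has cone angle $\theta_v$ and curvature $K_v=2\pi-\theta_v\in\frac{2\pi}k\mathbb Z$. The curvatures sum to $4\pi$. For $A\subset T$ we write $K(A)$ for the total curvature in $A$, and $A^s$ for the closed $s$-neighbourhood of $A$.

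If a set $Z$ of vertices contains all cone points, then $\sum_{v\in Z}\theta_v\le2\pi|Z|$. Every point is joined to a nearest point of $Z$ by a straight segment, so
$$\operatorname{area}(Z^s)\le\pi|Z|s^2. \tag{3}$$

## 3. The main lemmas

The first lemma supplies the multipliers.

**Lemma 1.** *Let $Z$ be a set of vertices of a tiled sphere that contains all cone points. Let $A_1,\dots,A_l$ be the components of $Z^2$, the closed $2$-neighbourhood of $Z$, and let $\mu_i\equiv K(A_i)\pmod{2\pi}$ be real numbers. Let $p$ be a point at distance at least $R\ge20$ from $Z$. Assume that either*

*(i) $\mu_i=K(A_i)$ for all $i$, or*

*(ii) the open ball $B(p,R)$ is an embedded euclidean disk.*

*Then there is a Lipschitz function $u$, constant on each $A_i$ and zero on $B(p,R/2)$, such that*
$$\sum_i\mu_i\,u(A_i)-\int|\nabla u|^2\ \ge\ \frac{\pi}{k-1}\log\frac{R}{|Z|}-C,\qquad \int|\nabla u|^3\le C.$$

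**Lemma 2.** *A simplicial convex ideal polyhedron with $n$ vertices, of which $z$ have degree different from six, has volume at most $2v_3n-\frac{11\pi}{10}\log n-cz+C$.*

**Lemma 3.** *For large $n$, a hyperbolic link with an $n$-crossing diagram has volume at most $v_8n-\frac{7\pi}3\log n+10\pi\log\log n+C$.*

**Lemma 4.** *For all large $n$ there exist*

*(a) a convex ideal polyhedron with at most $n$ vertices and volume at least $2v_3n-\frac{11\pi}{10}\log n-C$;*

*(b) a right-angled ideal polyhedron with at most $n$ vertices and volume at least $\frac{v_8}2n-\frac{7\pi}{6}\log n-C$.*

Pushing the vertices of a polyhedron radially to infinity enlarges their convex hull. An arbitrarily small perturbation then makes the hull simplicial. So Lemmas 2 and 4(a) imply Theorem 2.

For the other statements we use the following result of Champanerkar, Kofman and Purcell [CKP3], with hyperbolicity due to Menasco [Me]: *if $P$ is a right-angled ideal polyhedron, then the alternating link whose projection is the 1-skeleton of $P$ is hyperbolic and has volume at least $2\operatorname{vol}P$.* Together with Lemmas 3 and 4(b), this gives Theorem 1 and the Corollary.

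## 4. Proof of Lemma 1

We enlarge the sets $A_i$ step by step, and let $u$ slope across the regions they sweep out.

### 4.1. Growth of the perimeter

We need the following form of Fiala's inequality; compare [BZ].

**Claim.** *Let $A$ be a connected union of closed balls of radius at least $2$, one about each point of $Z\cap A$. Suppose that $A^s\neq T$ and that $A^s\setminus A$ contains no point of $Z$. Then $L(\tau)=\operatorname{length}\partial A^\tau$ satisfies*
$$L(\tau)\le L(0)+(2\pi-K(A))\,\tau\qquad(0\le\tau\le s).$$

*Proof.* The boundary of $A^\tau$ consists of finitely many convex circular arcs of radius at least $2$. Every point of $\partial A^{\tau+\varepsilon}$ lies on an outward normal of one of these arcs. Hence $L(\tau+\varepsilon)\le(1+\varepsilon/2)L(\tau)$, and it suffices to bound $L'$ almost everywhere.

For almost every $\tau$, the set $A^\tau$ is a connected surface with boundary. Let $\kappa$ be the total curvature of its boundary arcs, and let $-\beta_i$ be the turning angles at the reflex corners between them. By the Gauss–Bonnet formula,
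$$L'=\kappa-\sum2\tan\frac{\beta_i}2\le\kappa-\sum\beta_i=2\pi\chi(A^\tau)-K(A)\le2\pi-K(A).\qquad\square$$

### 4.2. The construction

At each stage we have disjoint connected sets $A$. Each carries a number $\mu(A)\equiv K(A)\pmod{2\pi}$ and a number $\lambda(A)\ge\operatorname{length}\partial A$. Put $\Lambda=\sum\lambda(A)$.

We start with $u=0$ and the sets $A_i$, with $\mu(A_i)=\mu_i$ and $\lambda(A_i)=2\sum_{v\in Z\cap A_i}\theta_v$. The initial value $\Lambda_0$ satisfies $c|Z|\le\Lambda_0\le4\pi|Z|$.

The curvatures sum to $4\pi$, so one of the current sets satisfies
$$K:=K(A)\ge4\pi\lambda(A)/\Lambda>0. \tag{4}$$
For this set put
$$m=\min(|\mu(A)|,K),\qquad\gamma=\frac{(k-1)m^2}{K},\qquad g=\frac{2\pi m}{K\Lambda}.$$
Then $\gamma\ge2\pi-K$. This is clear if $K\ge2\pi$. Otherwise $K=2\pi j/k$ with $1\le j\le k-1$. In that case $m\ge\frac{2\pi}k\min(j,k-j)$, and $(k-1)\min(j,k-j)^2\ge j(k-j)$.

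Let $s$ be the minimum of $1$, the distance from $A$ to the other sets, and its distance to $B(p,R/2)$. A step consists of three operations.

1. Add $\operatorname{sign}(\mu(A))\,g\,\big(s-\operatorname{dist}(\cdot,A)\big)_+$ to $u$.
2. Replace $A$ by $A^s$, and $\lambda(A)$ by $\lambda(A)+\gamma s$. The Claim allows this.
3. Merge any sets that now touch, adding their values of $\lambda$ and of $\mu$.

Stop when a set touches the closure of $B(p,R/2)$. This takes finitely many steps, since each earlier step has $s=1$ or causes a merger.

### 4.3. The estimate

The shells $A^s\setminus A$ of different steps have disjoint interiors. A shell has area at most $s(\lambda+\gamma)$, and $|\nabla u|=g$ on it. By (4), $g^2\lambda\le mg/2$. A step therefore increases $\sum\mu_iu(A_i)-\int|\nabla u|^2$ by at least
$$mgs-g^2s(\lambda+\gamma)\ \ge\ \frac{\pi}{k-1}\,\frac{\gamma s}{\Lambda}-C\frac{\gamma s}{\Lambda^2}.$$
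It increases $\int|\nabla u|^3$ by at most $C\gamma s/\Lambda^2$.

The step increases $\Lambda$ by $\gamma s$, and $\gamma\le C|Z|\le C\Lambda$. Summing over all steps gives
$$\sum\frac{\gamma s}{\Lambda^2}\le C,\qquad\sum\frac{\gamma s}{\Lambda}\ge\log\frac{\Lambda_{\rm end}}{\Lambda_0}.$$
It remains to show that $\Lambda_{\rm end}\ge cR$.

In case (i), $\gamma=(k-1)K\ge\pi$ at every step, and the step lengths sum to at least $R/2-2$.

In case (ii), the last set $A$ meets every circle about $p$ with radius in $(R/2,R)$. If all these circles meet $\partial A$, then $\partial A$ has length at least $R/2$. Otherwise one of them lies in the interior of $A$. Then $\partial A$ separates that circle from $B(p,R/2)$, and has length at least $\pi R$. $\square$

## 5. Proof of Lemma 2

Realize the boundary complex of the polyhedron $P$ as a tiled sphere $T$ with $k=6$. Let $Z$ be its set of cone points, so that $|Z|=z$. Let $p$ be a vertex whose distance $R$ from $Z$ is maximal. By (3),
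$$R+1\ge c\sqrt{n/z}. \tag{5}$$

Place $p$ at infinity in the half-space model. The faces $t$ not containing $p$ project to euclidean triangles, with angles $\frac\pi3+x^t_v$. The deficit $D=(2n-4)v_3-\operatorname{vol}P$ equals
$$D=\deg(p)\,v_3+\sum_{t\not\ni p}\psi(x^t).$$
At every vertex $v$ outside the closed star of $p$, the angles sum to $2\pi$. Thus
$$\sum_{t\ni v}x^t_v=K_v. \tag{6}$$

Since $\sum(6-\deg v)=12$, at least $z/4$ vertices have degree at most five. If such a vertex lies outside the closed star of $p$, then (6) gives a triangle with $x_v^t\ge\pi/15$. By (1),
$$\deg(p)\,v_3+\sum_{t\not\ni p,\ t\cap Z\ne\emptyset}\psi(x^t)\ge cz-C. \tag{7}$$
If $R<20$, then $z\ge cn$ by (5), and (7) proves the lemma.

Suppose $R\ge20$. Let $u_1$ be given by Lemma 1(i). With $d=\operatorname{dist}(\cdot,p)$, put
$$u_0=\min\Big(0,\ \log\frac{2\max(d,2)}{R}\Big),\qquad u=u_0+u_1.$$
The circle $\{d=r\}$ has length at most $2\pi r$ for $r<R$. The gradients of $u_0$ and $u_1$ have disjoint supports. Hence $\int|\nabla u|^3\le C$ and
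$$\sum_vK_vu(v)-4\pi u(p)-\int|\nabla u|^2\ge\frac\pi5\log\frac Rz+2\pi\log R-C. \tag{8}$$

Put $w_v=u(v)$ for $v\in Z$. For any other vertex, let $w_v$ be the mean of $u$ over its Voronoi cell $H$, a regular hexagon of area $\sqrt3/2$. Then $w$ is constant on each triangle meeting $Z$, and on the closed star of $p$. Along an edge with flat endpoints and unit vector $e$, the difference of $w$ is
$$\Delta w=\frac1{|H|}\int_0^1\!\!\int_{H+\tau e}\partial_eu\ d\tau .$$
The gradient of $u$ vanishes within distance $2$ of $Z$. Near every other point, for each $\tau$ and each of the three edge directions, the cells $H+\tau e$ tile the developed surface. Jensen's inequality gives
$$\sum_{\rm edges}(\Delta w)^2\le\frac{2}{\sqrt3}\cdot\frac32\int|\nabla u|^2,\qqu\ \sum_{\rm edges}|\Delta w|^3\le C.$$
In particular $\sum_tq(w|_t)\le\int|\nabla u|^2$.

All the $x_v^t$ together sum to zero. So by (6), those at vertices of the closed star of $p$ sum to $-4\pi$, and
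$$\sum_{t\not\ni p}\langle x^t,w|_t\rangle=\sum_vK_vu(v)-4\pi u(p).$$
Apply (7) to the triangles meeting $Z$, and (2) to the others. By (8) and (5),
$$D\ge cz+\frac{11\pi}{5}\log R-\frac\pi5\log z-C\ge\frac{11\pi}{10}\log n+cz-\frac{13\pi}{10}\log z-C.$$
The term $\log z$ is absorbed by decreasing $c$ and increasing $C$. $\square$

## 6. Proof of Lemma 3

Let $D=v_8n-\operatorname{vol}(S^3\setminus L)$. We may assume that $D\le10\log n$. Since $L$ is hyperbolic, the diagram is connected and each component has both an overcrossing and an undercrossing.

### 6.1. The triangulation

We use the standard triangulation of the link complement with two extra vertices $N$ and $S$, above and below the projection sphere [W]. It has one tetrahedron for each *corner* $t=(X,f)$, where $X$ is a crossing and $f$ is a face of the diagram. The vertices of this tetrahedron are $N$, $S$, and ideal vertices $O$, $U$ on the over- and understrand at $X$.

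Cutting the link at its undercrossings divides it into *over-arcs*. Cutting it at its overcrossings divides it into *under-arcs*. The edge classes of the triangulation are as follows.

- The edge $NS$ corresponds to $f$, and $OU$ corresponds to $X$.
- The edges $NO$ and $NU$ correspond to the over-arcs containing the upper and the lower half-edge of the corner.
- The edges $SO$ and $SU$ correspond to the under-arcs containing these half-edges.

Let $X_o$ and $X_u$ be the crossings at the other ends of the upper and the lower half-edge. A diagram edge is *alternating* if it has one upper and one lower end.

Map the vertices of the lifted triangulation equivariantly to $\partial\mathbb H^3$. Send the cusps to their parabolic fixed points, and choose the images of $N$ and $S$ generically. For every such *placement*, the signed volumes of the $4n$ straightened tetrahedra sum to the volume of the link. This is the usual degree-one straightening argument [F] when $N$ and $S$ are interior points, and it follows for ideal points by continuity.

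The shape of the tetrahedron $t$ is
$$\zeta_t=\frac{(U-S)(O-N)}{(O-S)(U-N)}.$$
If $t$ is positively oriented, let $(\alpha,\beta,\gamma)=(\frac\pi2,\frac\pi4,\frac\pi4)+x^t$ be its angles at $NS$, $NO$, $NU$. These are also its angles at $OU$, $SU$, $SO$. The case $x^t=0$ corresponds to one value $\zeta_t^0\in\{i,-i\}$. Since $|\arg\zeta_t|=\alpha$ and $|\zeta_t|=\sin\beta/\sin\gamma$, formula (1) gives
$$\psi(x^t)=\tfrac14\big|\log(\zeta_t/\zeta_t^0)\big|^2+O(|x^t|^3). \tag{9}$$

Let $\delta_X$ be $v_8$ minus the sum of the four signed volumes at $X$. Then $D=\sum\delta_X$.

If all four tetrahedra are positively oriented, their angles $\alpha$ sum to $2\pi$. The terms $dV_0(a)x^t$ then cancel, and $\delta_X=\sum\psi(x^t)$. Otherwise $\delta_X\ge v_8-3v_3>0$. With $\varepsilon_t=\min(1,|\zeta_t-\zeta_t^0|)$, we obtain
$$\sum_t\varepsilon_t^2\le CD. \tag{10}$$

### 6.2. Defects

Call a crossing *good* if its four tetrahedra are positively oriented with $|x^t|<1/10$. Call a face *regular* if it has four sides, all alternating, and all its crossings are good. Let $T$ be the tiled sphere dual to the diagram. Its squares are the crossings and its vertices are the faces.

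The link of $N$ is a triangulated sphere with one triangle for each corner. Its vertices are the faces and the over-arcs. Sending a lift of $N$ to infinity maps this sphere to the plane.

Give each collapsed edge an arbitrary direction. Then all angles of all triangles are defined modulo $2\pi$. Choose real representatives that sum to $\pi$ in each triangle, using the true angles for positively oriented triangles. Let $x^{N,t}$ be their deviations from $(\frac\pi2,\frac\pi4,\frac\pi4)$, and let $e_N(v)$ be the sum of these deviations at a vertex $v$.

The angles at each vertex sum to a multiple of $2\pi$. An over-arc passing over $j$ crossings carries $4j$ angles $\beta$ and four angles $\gamma$. Therefore
$$e_N(f)\equiv K_f,\qquad e_N(\text{arc})\equiv(1-j)\pi\pmod{2\pi}. \tag{11}$$

**There are at most $CD$ irregular faces.** By (10), at most $CD$ crossings are bad. By (11), every face with at most three sides, and every over-arc with $j=0$, meets a bad crossing. Euler's formula $\sum_f(4-\deg f)=8$ then bounds the number of faces with five or more sides.

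The over-arcs with $j=0$ are the edges with two lower ends. Each corner has one upper and one lower half-edge, so:

> $(*)$ Every face has as many sides with two upper ends as sides with two lower ends.

This bounds the number of all non-alternating edges, and the assertion follows.

### 6.3. Moving the poles

The deficit $D$ does not depend on the placement. We now choose a placement for which most of it is concentrated around one crossing.

Start with any placement, and put $r=\lfloor\sqrt n/(\log n)^2\rfloor$. By (3), all but $o(n)$ crossings are at distance more than $2r$ from the irregular faces. Around each of these crossings, develop a block of $(2r+1)^2$ squares. Each corner occurs at most $Cr^2$ times in all the blocks together. By (10), there is a block, centred at a crossing $p$, on which
$$\sum\varepsilon_t^2\le Cr^2D/n\le C(\log n)^{-3}. \tag{12}$$

Identify this block with a planar square, with complex coordinate $w$ and with the crossings at the Gaussian integers. In the link of $N$, the corner $(X,f)$ is the right isosceles triangle with vertices $f,X,X_u$. Here a crossing stands for the over-arc passing over it.

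Let $F_N$ be the piecewise affine map that sends these vertices to their positions, with $N$ at infinity. Choose $w$ so that $F_N$ preserves orientation. On each triangle,
$$|\bar\partial F_N|\le C\varepsilon_t|\partial F_N|,$$
and $\log\partial F_N$ changes by $O(\varepsilon_t+\varepsilon_{t'})$ across an edge.

Effective resistances in a square grid of side $r$ are $O(\log r)$. So by (12), the oscillation of $\log\partial F_N$ is at most $\eta=C/\log n$. After composing with a similarity, we have $F_N(0)=0$ and $dF_N=dw+O(\eta)$. In particular $F_N$ is injective, so $B(p,r/2)$ is an embedded disk in $T$.

The same argument applies to the link of $S$, whose triangles have vertices $f,X,X_o$. This link sees the diagram from the other side, so we obtain $F_S(0)=0$ and $dF_S=d\bar w+O(\eta)$.

Now move $N$ to a generic point $\nu_N$ with $|\nu_N|<1$ in the first chart. Move $S$ to such a point $\nu_S$ in the second chart. This multiplies $\zeta_t$ by
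$$\frac{F_N(X)-\nu_N}{F_N(X_u)-\nu_N}\cdot\frac{F_S(X)-\nu_S}{F_S(X_o)-\nu_S}.$$
The two factors are independent of each other, because each involves only cusps and the pole being moved. For a face centred at $w$, the new shapes satisfy
$$\log\frac{\zeta_t^{\rm new}}{\zeta^0_t}=\frac{X-X_u}{w}+\overline{\Big(\frac{X-X_o}{w}\Big)}+O\Big(\varepsilon_t+\frac\eta{|w|}+\frac1{|w|^2}\Big).$$
Hence there is an absolute constant $r_0$ such that all faces with $r_0\le|w|\le r/2$ remain regular.

Around a face, $X-X_u$ runs through the four unit lattice vectors, and $X-X_o=\pm i(X-X_u)$ with a fixed sign. The squared moduli of the four main terms therefore sum to $8/|w|^2$. We have $\eta\log r\le C$, and $\sum\varepsilon_t/|w|\le C$ by (12) and the Cauchy–Schwarz inequality. So (9) gives, for the new placement,
$$\sum_{r_0\le|w|\le r/8}\psi(x^t)\ \ge\ 4\pi\log r-C. \tag{13}$$

### 6.4. The multipliers

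We keep the new placement. Let $Z$ be the set of irregular faces outside $B(p,r_0)$. It contains all cone points, it has at most $CD$ elements, and its distance from $p$ is at least $R=r/2$. Let $A_i$ be the components of its closed $2$-neighbourhood.

We have $e_N=0$ at each regular face. The same holds at each over-arc that borders only regular faces. Indeed, $e_N$ is there both small and a multiple of $2\pi$.

Assign to $A_i$ its irregular faces and the over-arcs that border them. This is unambiguous: all irregular faces along one over-arc lie in the same component. Let $\mu_i$ be the sum of $e_N$ over the faces and arcs assigned to $A_i$.

For an over-arc, $1-j$ is the number of its edges with two lower ends minus the number with two upper ends. Both faces beside a non-alternating edge are irregular. So $(*)$ shows that these numbers sum to zero over $A_i$. By (11), $\mu_i\equiv K(A_i)\pmod{2\pi}$.

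Let $u_N$ be given by Lemma 1(ii), with $k=4$. Define weights as follows.

- For a crossing, $a_X$ is the mean of $u_N$ over the square $X$.
- For a face, $a_f$ is the mean of $a_X$ over its corners.
- An over-arc has weight $a_X$, where $X$ is a crossing it passes over, or an endpoint if there is none.

The last definition is consistent, because $u_N$ is constant on each $A_i$. Each corner now carries three weights $a|_t$. They are equal at an irregular face, and they vanish within distance $r/8+2$ of $p$. At a regular face they are $(a_f,a_X,a_{X_u})$. Summing by vertices gives
$$\sum_t\langle x^t,a|_t\rangle=\sum_i\mu_i\,u_N(A_i). \tag{14}$$
Here we may write $x^t$ for $x^{N,t}$, since corners with equal weights contribute nothing.

Repeat the construction for $S$ and the under-arcs. This gives a function $u_S$ and weights $b$, equal to $(b_f,b_X,b_{X_o})$ at a regular face. We apply (2) with the weights $a|_t+b|_t$.

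Number the crossings of a regular face cyclically, and put $\hat a_j=a_j-a_f$ and $\hat b_j=b_j-b_f$. Write $a'=a_1-a_2+a_3-a_4$, and similarly $b'$. The four corners of the face contribute
$$\sum q=\frac12\sum_j\Big((\hat a_j+\hat b_j)^2+(\hat a_{j-1}+\hat b_{j+1})^2\Big)=\sum_j\hat a_j^2+\sum_j\hat b_j^2+\frac12a'b'.$$
Since $\sum\hat a_j^2+\frac14a'^2=\frac12\sum(a_{j+1}-a_j)^2$, this is at most
$$\frac12\sum_j\big((a_{j+1}-a_j)^2+(b_{j+1}-b_j)^2\big).$$

Each diagram edge borders two faces. Sliding a square onto its neighbour and applying Jensen's inequality, as in Section 5, gives
$$\sum_{\rm edges}(\Delta a)^2\le\int|\nabla u_N|^2,\qquad\sum_{\rm edges}|\Delta a|^3\le C,$$
and the same for $b$.

Use (13) near $p$, and (2) at the other regular faces. With (14) and Lemma 1, we obtain
$$D\ \ge\ 4\pi\log r+2\cdot\frac\pi3\log\frac{r}{|Z|}-C .$$
Finally, $\log r=\frac12\log n-2\log\log n+O(1)$ and $|Z|\le C\log n$. Hence $D\ge\frac{7\pi}3\log n-10\pi\log\log n-C$. $\square$

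## 7. Volume computations. Proof of Lemma 4

### 7.1. Two families of tiled spheres

Let $m,t_1,\dots,t_4$ be integers with each $t_i$ close to $m/3$.

For $k=6$, take a regular tetrahedron of side $m$ and cut off corner tetrahedra of sides $t_i$. Its surface is a tiled sphere with $2m^2-\sum t_i^2+2$ vertices. Twelve have degree five and the others have degree six.

For $k=4$, cut right isosceles triangles with legs $t_i$ from the corners of an $m\times m$ square, and double the resulting octagon. The half-squares along the cuts pair up. This gives a tiled sphere with $2m^2-\sum t_i^2$ squares. Eight vertices have degree three and the others have degree four.

Given a large $n$, let $m$ be least with $N_m:=2m^2-4\lfloor m/3\rfloor^2\ge n$. Then $N_m-n\le4m$. Choose an odd number $j$ with $2\le2j-(N_m-n)\le6$.

By the three-square theorem, $2j$ is a sum of two odd squares and one even square. Hence $j=y_1^2+y_2^2+2y_3^2$ for some integers $y_i$. Put
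$$(t_1,\dots,t_4)=\lfloor m/3\rfloor(1,1,1,1)+(y_3+y_1,\ y_3-y_1,\ -y_3+y_2,\ -y_3-y_2).$$
Then $2m^2-\sum t_i^2=N_m-2j\in[n-6,n-2]$, and $t_i=m/3+O(\sqrt m)$. Also $\log m=\frac12\log n+O(1)$.

### 7.2. The conformal map

Choose $p$ near the centre of a hexagonal face ($k=6$) or of an octagon ($k=4$). Take $p$ to be a vertex in the first case and the centre of a square in the second. Call $p$ and the cone points *special*.

After rescaling by $1/m$, the surfaces converge to a fixed one. So there is $\rho=cm$ such that the $\rho$-balls about the special points are disjoint standard cones or disks. Moreover, every other point is the centre of an embedded flat disk of radius
$$\varrho=\min(\rho,\text{distance to the special points}).$$

Let $\Phi:T\to\hat{\mathbb C}$ be a conformal map with $\Phi(p)=\infty$. In flat coordinates put $h=\Phi''/\Phi'$. Koebe's distortion theorem gives $|h|\le C/\varrho$ and $|h'|\le C/\varrho^2$.

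Near a cone point, $\Phi$ is a univalent function of $w^{k/(k-1)}$. Near $p$, the function $1/(\Phi-\omega)$ is univalent, where $\omega$ is any value omitted there. So for $|w|\le\rho/2$ the same theorem gives, respectively,
$$h=\frac1{(k-1)w}+O\Big(\frac1m\Big),\qquad h=-\frac2w+O\Big(\frac1m\Big).$$
There are $2k$ cone points, each of angle $2\pi(k-1)/k$. Hence
$$\frac14\int_{\varrho\ge1}|h|^2=\Big(\pi+\frac{\pi}{2(k-1)}\Big)\log n+O(1),\qquad\int_{\varrho\ge1}\varrho^{-3}\le C. \tag{15}$$

### 7.3. Proof of (a)

Let $k=6$, and let $P$ be the convex hull of the images of the vertices under $\Phi$. Discard the boundedly many triangles within distance $r_0$ of the special points, where $r_0$ is a large constant. Replace each remaining triangle by the straight triangle spanned by the images of its vertices.

These straight triangles have disjoint interiors. Indeed, on disks of radius $10$ the map $\Phi$ is $C^1$-close to a similarity. Overlapping straight triangles would therefore come from nearby triangles of $T$, and on those the piecewise affine map is injective. So the ideal tetrahedra over the straight triangles have disjoint interiors, and they lie in $P$.

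For a triangle $t=w_1w_2w_3$, oriented counterclockwise, the image angle at $w_1$ is
$$\frac\pi3+\frac12\operatorname{Im}\big(h\,(w_3-w_2)\big)+O(\varrho^{-2}).$$
Thus $|x^t|^2=\frac38|h|^2+O(\varrho^{-3})$. By (1), the tetrahedron over $t$ has volume
$$v_3-\frac{\sqrt3}{16}|h|^2+O(\varrho^{-3})=v_3-\frac14\int_t|h|^2+O(\varrho^{-3}).$$
There are $2n+O(1)$ such tetrahedra, so (15) proves (a).

### 7.4. Proof of (b)

Let $k=4$. The graph of $T$ has no cycles of length less than four, and each 4-cycle bounds a square. By Rivin's theorem [Ri96], $T$ is dual to a right-angled ideal polyhedron $P$. Its number of vertices lies between $n-6$ and $n$.

Send the vertex of $P$ dual to the square of $p$ to infinity. The faces of $P$ give an orthogonal circle pattern, with radii $r_v$ indexed by the vertices of $T$. The four corners of the square of $p$ correspond to lines, with $r_v=\infty$. On each oriented edge other than the sides of that square, put
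$$x(v,v')=2\arctan(r_{v'}/r_v)-\frac\pi2 .$$

Call an antisymmetric function $y$ on these edges *coherent* if it satisfies three conditions:

1. $|y|\le\pi/2$.
2. $y=\pi/2$ on each edge from a circle to a line.
3. $\sum_{v'}y(v,v')=K_v$ at each circle $v$.

The function $x$ is coherent, and Milnor's formula gives
$$\operatorname{vol}P=\sum_{\rm edges}W(x),\qquad W(x)=Л\Big(\frac\pi4+\frac x2\Big)+Л\Big(\frac\pi4-\frac x2\Big)=\frac{v_8}4-\frac{x^2}4+O(x^4).$$
The function $W$ is concave, and $W'(x(v,v'))=\frac12(\log r_v-\log r_{v'})$ on edges between circles. So $x$ is a critical point among coherent functions, and hence a maximum:
$$\operatorname{vol}P\ge\sum W(y)\quad\text{for every coherent }y. \tag{16}$$

We construct $y$ from two pieces. Let $y_1$ be the flux of $\nabla\log|\Phi'|$ across the dual edges. It satisfies condition 3 at every circle. Near a cone point, $|y_1|\le\pi/6+O(1/m)$. Away from the special points, $|y_1|\le C/\varrho$ and $y_1(e)=\partial_e\log|\Phi'|+O(\varrho^{-2})$.

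Near $p$, take the regular square pattern of orthogonal circles and invert it about $p$. Its radii are proportional to $(|w|^2-\frac12)^{-1}$. The associated function $y_0$ satisfies conditions 1–3 near $p$, and $|y_0|\le C/|w|$.

Both $y_0$ and $y_1$ have total flux $-4\pi$ through curves around $p$. On an annulus $r_0\le|w|\le2r_0$, their difference is therefore the coboundary of a function on the squares. This function has increments $O(1/r_0)$, and we may take it to be bounded by $C$.

Multiply it by a cutoff function with increments $O(1/r_0)$. This gives a function $y$ satisfying condition 3 that equals $y_0$ inside the annulus and $y_1$ outside. On the annulus, $y=O(1/r_0)$. For a large constant $r_0$ and large $n$, the function $y$ is coherent.

There are $2n+O(1)$ edges, and $\sum y^2=\int_{\varrho\ge1}|h|^2+O(1)$. So (15) and (16) give
$$\operatorname{vol}P\ge\frac{v_8}2n-\frac{7\pi}6\log n-C.\qquad\square$$

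## References

[A13] C. Adams, *Triple crossing number of knots and links*, J. Knot Theory Ramifications 22 (2013).

[A17] C. Adams, *Bipyramids and bounds on volumes of hyperbolic links*, Topology Appl. 222 (2017).

[ABEV] S. Alexandrov, N. Bogachev, A. Egorov, A. Vesnin, *On volumes of hyperbolic right-angled polyhedra*, Sb. Math. 214 (2023).

[AO] N. Abrosimov, V. Ogarko, *Volume maxima and irrational dihedral angles for ideal polyhedra with eight to twelve vertices*, arXiv:2612.24904.

[At] C. Atkinson, *Volume estimates for equiangular hyperbolic Coxeter polyhedra*, Algebr. Geom. Topol. 9 (2009).

[BPS] A. Bobenko, U. Pinkall, B. Springborn, *Discrete conformal maps and ideal hyperbolic polyhedra*, Geom. Topol. 19 (2015).

[BS] A. Bobenko, B. Springborn, *Variational principles for circle patterns and Koebe's theorem*, Trans. Amer. Math. Soc. 356 (2004).

[BZ] Yu. Burago, V. Zalgaller, *Geometric Inequalities*, Springer, 1988.

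[CKP1] A. Champanerkar, I. Kofman, J. Purcell, *Geometrically and diagrammatically maximal knots*, J. Lond. Math. Soc. 94 (2016).

[CKP2] A. Champanerkar, I. Kofman, J. Purcell, *Volume bounds for weaving knots*, Algebr. Geom. Topol. 16 (2016).

[CKP3] A. Champanerkar, I. Kofman, J. Purcell, *Right-angled polyhedra and alternating links*, Algebr. Geom. Topol. 22 (2022).

[F] S. Francaviglia, *Hyperbolic volume of representations of fundamental groups of cusped 3-manifolds*, Int. Math. Res. Not. (2004).

[J] R. Jerrard, *Lower bounds for generalized Ginzburg–Landau functionals*, SIAM J. Math. Anal. 30 (1999).

[KS] K. Krasnov, J.-M. Schlenker, *On the renormalized volume of hyperbolic 3-manifolds*, Comm. Math. Phys. 279 (2008).

[Me] W. Menasco, *Closed incompressible surfaces in alternating knot and link complements*, Topology 23 (1984).

[Mi] J. Milnor, *Hyperbolic geometry: the first 150 years*, Bull. Amer. Math. Soc. 6 (1982).

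[Ri94] I. Rivin, *Euclidean structures on simplicial surfaces and hyperbolic volume*, Ann. of Math. 139 (1994).

[Ri96] I. Rivin, *A characterization of ideal polyhedra in hyperbolic 3-space*, Ann. of Math. 143 (1996).

[Sa] E. Sandier, *Lower bounds for the energy of unit vector fields and applications*, J. Funct. Anal. 152 (1998).

[Sp] B. Springborn, *A variational principle for weighted Delaunay triangulations and hyperideal polyhedra*, J. Differential Geom. 78 (2008).

[STT] D. Sleator, R. Tarjan, W. Thurston, *Rotation distance, triangulations, and hyperbolic geometry*, J. Amer. Math. Soc. 1 (1988).

[W] J. Weeks, *Computation of hyperbolic structures in knot theory*, in Handbook of Knot Theory, Elsevier, 2005.
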